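\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\id}{{\rm id}}
\newcommand{\de}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\ie}{{\rm i}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
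\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Ab}{{\mathbf A}}
\newcommand{\Bb}{{\mathbf B}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Dc}{{\mathcal D}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Ic}{{\mathcal I}}
\newcommand{\Jc}{{\mathcal J}}
\newcommand{\Mc}{{\mathcal M}}
\newcommand{\Nc}{{\mathcal N}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\Uc}{{\mathcal U}}
\newcommand{\Vc}{{\mathcal V}}
\newcommand{\ag}{{\mathfrak a}}
\newcommand{\bg}{{\mathfrak b}}
\newcommand{\cg}{{\mathfrak c}}
\renewcommand{\gg}{{\mathfrak g}}
\newcommand{\hg}{{\mathfrak h}}
\newcommand{\kg}{{\mathfrak k}}
\newcommand{\mg}{{\mathfrak m}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\qg}{{\mathfrak q}}
\newcommand{\sg}{{\mathfrak s}}
\newcommand{\tg}{{\mathfrak t}}
\newcommand{\ug}{{\mathfrak u}}
\newcommand{\vg}{{\mathfrak v}}
\newcommand{\wg}{{\mathfrak w}}
\newcommand{\zg}{{\mathfrak z}}

\begin{document}

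\title{Connected Lie groups of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the connected Lie groups of type~I in terms of their coadjoint orbits. This extends the theorems of Auslander and Kostant on solvable groups and of Puk\'anszky on groups with cocompact radical, with no restriction on the Levi factor or on the fundamental group. We also prove a dichotomy for every simply connected Lie group: either the regular representation is type~I and the reduced $C^*$-algebra has an essential type~I ideal, or the regular representation is type~II and the reduced $C^*$-algebra is antiliminary. In particular, this dichotomy holds for the reduced crossed products of all linear dynamical systems of simply connected Lie groups.
\end{abstract}

\maketitle

\section{Introduction}

The main theorem of this paper decides whether an arbitrary connected Lie group $G$ is type~I. Let $T$ be a maximal compact subgroup of the radical of the algebraic hull of $\Ad(G)$. This is a torus acting on $\gg^*$. We call $\xi\in\gg^*$ \emph{tame} if the coadjoint orbit $G\xi$ is locally closed and every 2-torus swept out in $G\xi$ by two circle subgroups of $T$ has symplectic area in $2\pi\QQ$. We prove that $G$ is type~I if and only if every $\xi$ that is integral on the largest central torus of $G$ is tame, and also if and only if $C^*_r(G)$ is type~I. For simply connected groups the condition says that all coadjoint orbits are locally closed and all these 2-tori are isotropic. (See Theorem~\ref{typeI} and Corollary~\ref{AK}.)

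Our second theorem concerns generic representations. If $G$ is simply connected, then either its regular representation is type~I and $C^*_r(G)$ has an essential type~I ideal, or its regular representation is type~II and $C^*_r(G)$ is antiliminary. The first case occurs exactly when the generic point of $\gg^*$ is tame. For a general connected Lie group the same alternative holds separately for each character of the central torus. (See Theorem~\ref{dichotomy}.)

A type~I criterion was found by Auslander and Kostant \cite{AuKo71} for simply connected solvable groups, and by Puk\'anszky \cite{Pu78} for simply connected groups with cocompact radical; see also \cite{Li82}. Semisimple groups \cite{HC53} and algebraic groups \cite{Di57} are type~I, and so are the simply connected solvable groups with $T\subseteq\Ad(G)$ \cite{Go78}. Dixmier \cite{Di61} showed that the property does not depend only on the Lie algebra. We know of no earlier criterion that covers all connected Lie groups.

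For simply connected solvable groups, Puk\'anszky \cite{Pu71} proved that the regular representation is either type~I or type~II. Belti\c t\u a and Belti\c t\u a \cite{BB21} asked for complementary information on the size of the type~III part, and obtained a topological dichotomy for the groups $\Vc\rtimes H$ given by linear actions of abelian Lie groups $H$. They also showed that for nonabelian nilpotent $H$ the locally closed orbits in $\Vc^*$ no longer determine the outcome. Theorem~\ref{dichotomy} shows that the dichotomy nevertheless persists, and identifies the condition that governs it. Its $C^*$-algebraic part appears to be new even for solvable groups.

Several of our tools are classical. The use of algebraic hulls follows Puk\'anszky \cite{Pu71}, and the successive reduction by unipotent subgroups follows Dixmier \cite{Di57} and Duflo \cite{Du82}. As in Poguntke's work \cite{Po83}, one arrives at multiplier representations of abelian groups. We keep track of the multiplier by a linear Dirac structure $\LL_\xi\subseteq\tg\oplus\tg^*$ in the sense of \cite{Co90}, which is unchanged by each reduction; for the relation between Dirac structures and noncommutative tori see \cite{TW04}. Dichotomies obtained from the rational values of a rational map occur in \cite{ACO16} and \cite{BB21}. To get an ideal, and not merely a conull set, of type~I representations, we lift a polynomial vanishing on the exceptional set to the enveloping algebra.

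Section~\ref{S2} contains auxiliary facts on types of representations, algebraic hulls, and bicharacters. In Section~\ref{S3} we study tame points and construct a canonical partition of $\gg^*$ into affine subspaces. The two theorems are proved in Section~\ref{S4}. In Section~\ref{S5} we apply them to linear dynamical systems, and show by examples that the dichotomy needs both the reduced $C^*$-algebra and the separation of the characters of the central torus.

\subsection*{General notation and terminology}
Locally compact groups are second countable, and unitary representations are strongly continuous and act on separable spaces. We write $L^\circ$ for the identity component of a group $L$ and $\lambda_L$ for its regular representation. A \emph{vector group} is a Lie group isomorphic to some $\RR^m$. An \emph{algebraic group} is the group of real points of a linear algebraic group defined over $\RR$. It has finitely many components, and its orbits in rational representations are locally closed.

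A von Neumann algebra is \emph{purely non-type~I} if it has no nonzero abelian projection. This property, like being type~I, passes to the commutant. A representation has either property if the von Neumann algebra that it generates does. A group or a separable $C^*$-algebra is type~I if all its factor representations, equivalently all its representations, are type~I. A $C^*$-algebra is \emph{antiliminary} if it has no nonzero closed two-sided ideal of type~I. (See \cite{Di69a}.)

\section{Preliminaries}\label{S2}

\subsection{Types of representations}

\begin{lemma}\label{vN}
The following assertions hold.
\begin{enumerate}[{\rm(i)}]
\item Finitely many mutually commuting von Neumann algebras of type~I generate a von Neumann algebra of type~I.
\item Let $\Ec\colon\Mc\to\Nc$ be a faithful normal conditional expectation. If $\Mc$ is type~I, so is $\Nc$. If $\Nc$ is purely non-type~I, so is $\Mc$.
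\item A direct integral of representations, almost all of which are purely non-type~I, is purely non-type~I.
\item Let $L'$ be an open normal subgroup of finite index in $L$. A representation of $L$ is type~I if its restriction to $L'$ is. Induction from $L'$ to $L$ preserves the property of being purely non-type~I.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $e$ and $f$ are abelian projections with central support $1$ in two commuting algebras, then $ef$ is such a projection in the algebra they generate.

(ii) The first assertion is Tomiyama's theorem \cite{To59}. For the second, suppose that $z\ne0$ is a central projection with $z\Mc$ of type~I. Then $\Ec(z)$ is a nonzero central element of $\Nc$, so $\Ec(z)e$ is invertible in $e\Nc$ for some central projection $e\neq0$ of $\Nc$. The map $x\mapsto xz$ is an isomorphism $e\Nc\to ez\Nc$, and $x\mapsto\Ec(x)(\Ec(z)e)^{-1}z$ is a faithful normal conditional expectation of the type~I algebra $ez\Mc e$ onto $ez\Nc$. Thus $e\Nc$ is type~I.

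(iii) An abelian projection of the algebra generated by $\int^\oplus\pi_y\,\de y$ is decomposable, and almost all its components are abelian projections of the algebras generated by the $\pi_y$.

(iv) The commutant $\sigma(L)'$ is the fixed-point algebra of an action of the finite group $L/L'$ on $\sigma(L')'$, so the first assertion follows from (ii). Now let $\Pi=\Ind_{L'}^L\sigma$, and let $p_1,\dots,p_r$ be the projections of its system of imprimitivity. Then $x\mapsto\sum_k p_kxp_k$ is a faithful normal conditional expectation of $\Pi(L)'$ onto the commutant of that system, which is isomorphic to $\sigma(L')'$. Apply (ii) again.
\end{proof}

We use Mackey's theory in the following form; see \cite{Ma58}, \cite{Gl61}, and \cite[Ch.~6]{Fo16}.

\begin{lemma}\label{Mackey}
Let $N$ be a closed abelian normal subgroup of a locally compact group $L$.
\begin{enumerate}[{\rm(i)}]
\item Let $\chi\in\widehat N$ have stabilizer $L_\chi$, and let $\sigma$ be a representation of $L_\chi$ that restricts to a multiple of $\chi$. Then $\sigma$ and $\Ind_{L_\chi}^L\sigma$ have isomorphic commutants. Every representation of $L$ whose spectral measure on $\widehat N$ is carried by $L\chi$ is induced in this way.
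\item If the spectral measure of a factor representation of $L$ is carried by a closed invariant subset of $\widehat N$ in which all orbits are locally closed, then it is carried by one orbit.
\end{enumerate}
\end{lemma}

\subsection{A compact torus of automorphisms}

\begin{setting}\label{sett}
The following notation is kept for the rest of the paper.
\begin{itemize}
\item $G$ is a connected Lie group, $Z$ is its center, and $C$ is the largest compact subgroup of $Z^\circ$. Their Lie algebras are $\gg$, $\zg$, $\cg$, and $n:=\dim\gg$.
\item For $\zeta\in\widehat C$ we consider the affine space $\Xi_\zeta:=\{\xi\in\gg^*\mid \ie\xi\vert_\cg=\de\zeta\}$, and $\Xi:=\bigsqcup_\zeta\Xi_\zeta$.
\item $\Ab$ is the Zariski closure of $\Ad(G)$ in ${\rm GL}(\gg)$, with Lie algebra $\ag$, and $A:=\Ab^\circ$. The group $\Ab$ acts on $\gg$ by automorphisms that fix $\zg$ pointwise.
\item $T$ is any maximal compact subgroup of the radical of $A$. It is a torus, with Lie algebra $\tg$ and unit lattice $\Lambda:=\Ker(\exp\colon\tg\to T)$.
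\item We regard $\widehat T$ as a lattice in $\tg^*$, and write $(\exp t)^\mu=\ee^{\ie\mu(t)}$ for $\mu\in\widehat T$. A subspace of $\tg$, $\tg^*$, or $\tg\oplus\tg^*$ is \emph{rational} if it is spanned by elements of $\Lambda$, $\widehat T$, or $\Lambda\oplus\widehat T$, respectively.
\end{itemize}
\end{setting}

For the Lie algebra $\bg$ of an algebraic group, ${}^u\bg$ denotes the Lie algebra of the unipotent radical. We recall that ${}^u\bg$ is the largest ideal of $\bg$ consisting of nilpotent operators, that it is the kernel of the trace form $(D,D')\mapsto{\rm Tr}(DD')$ on $\bg$, and that it contains $[\bg,{\rm rad}\,\bg]$. We also recall Chevalley's equality $[\ag,\ag]=[\ad\gg,\ad\gg]$. (See \cite{OV90}.)

\begin{lemma}\label{hull}
The torus $T$ acts on $G$ by automorphisms fixing $Z$ pointwise. Define $G_T:=G\rtimes T$, with the morphisms
$$p\colon G_T\to T,\quad p(g,s):=s,\qquad \alpha\colon G_T\to A,\quad \alpha(g,s):=\Ad(g)s.$$
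If $\Bb$ is an algebraic subgroup of $\Ab$ and $H:=\alpha^{-1}(\Bb)$, then $H^\circ Z$ has finite index in $H$, and the orbits of $H$ in any rational representation of $\Bb$ are locally closed.
\end{lemma}

\begin{proof}
The torus $T$ acts on the universal cover of $G$. If $\widetilde Z$ is the center of that cover, then $\widetilde Z^\circ$ is a vector group fixed pointwise by $T$. For $z\in\widetilde Z$ the map $s\mapsto s(z)z^{-1}$ is therefore a morphism $T\to\widetilde Z^\circ$, hence is trivial. This proves the first assertion.

There is a Levi decomposition $A=(A_sTA_d)\ltimes A_u$, where $A_s$ is semisimple, $A_d$ is a vector group of $\RR$-diagonalizable operators, $TA_d$ is central in the reductive factor, and $A_u$ is unipotent. The commutator subgroup is $A'=A_s\ltimes A_u'$, with $A'_u$ a connected subgroup of $A_u$. Hence $A'\cap T$ is finite and $A/A'T\simeq A_d\times(A_u/A_u')$ is a vector group. Since $A'\subseteq\Ad(G)$, the group $A_T:=\alpha(G_T)$ is the preimage of a linear subspace of $A/A'T$. So $A_T$ is closed and normal in $A$, and both $A/A_T$ and $A_T/A'T$ are vector groups.

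The map $A'\rtimes T\to A'T$ is a finite covering. Thus the image of $\pi_1(A'\rtimes T)$ has finite index in $\pi_1(A_T)$. This map factors through the surjection $G_T/Z=\Ad(G)\rtimes T\to A_T$, whose kernel therefore has finitely many components, by the exact homotopy sequence.

The group $B_1:=\Bb^\circ\cap A_T$ is the kernel of a morphism from a connected group to a vector group. Hence $B_1$ is connected and $\Bb^\circ/B_1$ is a vector group. Also $B_1$ has finite index in $\alpha(H)=\Bb\cap A_T$. It follows that $H/Z$ has finitely many components, that is, $[H:H^\circ Z]<\infty$.

Finally, let $O$ be a $\Bb$-orbit in a rational representation. It is locally closed and is a finite union of relatively open and closed $\Bb^\circ$-orbits. The stabilizer in $\Bb^\circ$ of any $v\in O$ has finitely many components, so its image in $\Bb^\circ/B_1$ is a linear subspace. Therefore $B_1v$ is closed in $O$. Every $H$-orbit in $O$ is a finite union of such sets.
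\end{proof}

\subsection{Linear Dirac structures and bicharacters}

Let $\wg$ be a finite-dimensional real vector space with a skew-symmetric bilinear form $\beta$ and a linear map $p\colon\wg\to\tg$. We define
$$\LL(\wg,\beta,p):=\{(p(w),\mu)\in\tg\oplus\tg^*\mid w\in\wg,\ \beta(w,\cdot)=\mu\circ p\}.$$
On the abelian group $\Delta:=\wg\times\widehat T$ we consider the multiplier
\begin{equation}\label{mult}
m((w,\mu),(w',\mu')):=\exp\ie\bigl(\tfrac12\beta(w,w')-\mu(p(w'))\bigr)
\end{equation}
and the bicharacter $\kappa(b,b'):=m(b,b')/m(b',b)$. The morphism $\Theta\colon\Delta\to\widehat\Delta=\wg^*\times T$, $\Theta(b):=\kappa(b,\cdot)$, is given by
$$\Theta(w,\mu)=(\beta(w,\cdot)-\mu\circ p,\ \exp p(w)).$$

\begin{lemma}\label{Dirac}
The space $\LL:=\LL(\wg,\beta,p)$ has the following properties.
\begin{enumerate}[{\rm(i)}]
\item $\dim\LL=\dim\tg$.
\item $\LL$ is rational if and only if $\Theta(\Delta)$ is closed. In that case every $m$-representation of $\Delta$ is type~I.
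\item If $\LL$ is not rational, there is a sequence $(b_k)$ in $\Delta$ with $\Theta(b_k)\to1$ and $\Theta(b_k)\notin\overline{\Theta(\wg)}$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $N:=\Ker\beta\cap\Ker p$. The range of the map $\wg\oplus\tg^*\to\wg^*$, $(w,\mu)\mapsto\beta(w,\cdot)-\mu\circ p$, is the annihilator of $N$. Its kernel thus has dimension $\dim\tg+\dim N$, and maps onto $\LL$ with kernel $N$.

(ii) We use the fact that the image of a lattice under a linear map is closed, equivalently discrete, if and only if the kernel is spanned by lattice vectors \cite[Ch.~VII, \S1]{Bo74}. The preimage of $\Theta(\Delta)$ in $\wg^*\oplus\tg$ is $W+\Phi(\Lambda\oplus\widehat T)$, where $W:=\{(\beta(w,\cdot),p(w))\mid w\in\wg\}$ and $\Phi(t,\mu):=(\mu\circ p,t)$. Since $\Phi^{-1}(W)=\LL$, the equivalence follows. By a theorem of Baggett and Kleppner \cite[\S3]{BK73}, all $m$-representations are type~I when $\Theta$ has closed range and is open onto its range. Openness is automatic here because $\Delta$ is second countable.

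(iii) Put $\Sigma:=\overline{\Theta(\wg)}$. If there is no such sequence, then $\Theta(\Delta)\cap O\subseteq\Sigma$ for some open neighborhood $O$ of $1$. As $O\Sigma=O\Theta(\wg)$, the image of $\Theta(\Delta)$ in $\widehat\Delta/\Sigma$ is then discrete. Let $\wg_0:=\Ker\beta$. The kernel of the restriction map $\widehat\Delta\to\wg_0^*$ is $\Theta(\wg)T$, which contains $\Sigma$ and is compact modulo $\Sigma$. Hence the image $\{\mu\circ p\vert_{\wg_0}\mid\mu\in\widehat T\}$ of $\Theta(\Delta)$ in $\wg_0^*$ is discrete. So $p(\wg_0)$ is rational, and $\Theta(\wg_0)=\exp p(\wg_0)$ is compact. Since $\Theta$ is proper on a complement of $\wg_0$ in $\wg$, we get $\Theta(\wg)=\Sigma$. Thus $\Theta(\Delta)$ is the preimage of a discrete subgroup of $\widehat\Delta/\Sigma$. It is therefore closed, and $\LL$ is rational by (ii).
\end{proof}

\section{Tame points and a canonical partition of $\gg^*$}\label{S3}

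\subsection{Tame points}

We write $p$ also for the projection $\gg_T=\gg\rtimes\tg\to\tg$. Since $[\gg_T,\gg_T]\subseteq\gg$, each $\xi\in\gg^*$ defines a form $\beta_\xi(Y,Y'):=\xi([Y,Y'])$ on $\gg_T$.

\begin{definition}\label{tame}
For $\xi\in\gg^*$ let $\tg_\xi:=\{t\in\tg\mid t\xi\in\gg\xi\}$, where $\gg\xi$ is the tangent space of the coadjoint orbit. For $t\in\tg_\xi$ choose $X_t\in\gg$ with $X_t\xi=t\xi$, and define
$$\omega_\xi(t,t'):=\xi([X_t,X_{t'}])\quad\text{for }t,t'\in\tg_\xi.$$
The point $\xi$ is \emph{tame} if $G\xi$ is locally closed and $\omega_\xi(t,t')\in2\pi\QQ$ for all $t,t'\in\Lambda\cap\tg_\xi$. We also put $\LL_\xi:=\LL(\gg_T,\beta_\xi,p)$.
\end{definition}

The group $\exp\tg_\xi$ acts on $G\xi$ and preserves its symplectic form. So for $t,t'\in\Lambda\cap\tg_\xi$, the number $\omega_\xi(t,t')$ is the symplectic area of the torus $(\RR/\ZZ)^2\to G\xi$, $(a,b)\mapsto\exp(at+bt')\xi$.

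\begin{lemma}\label{rational}
The orbit $G\xi$ is locally closed if and only if $\tg_\xi$ is rational. The point $\xi$ is tame if and only if $\LL_\xi$ is rational. Moreover $\LL_{g\xi}=\LL_\xi$ for all $g\in G_T$.
\end{lemma}

\begin{proof}
Let $H$ be the stabilizer of $\xi$ in $G_T$. By Lemma~\ref{hull}, $G_T\xi$ is locally closed, hence homeomorphic to $G_T/H$. So $G\xi$ is locally closed if and only if the subgroup $p(H)$ is closed in $T$. By the same lemma, $p(H^\circ)=\exp\tg_\xi$ has finite index in $p(H)$. This gives the first assertion.

Let $(t,\mu)\in\LL_\xi$, say $t=p(Y)$ with $\beta_\xi(Y,\cdot)=\mu\circ p$. Then $\beta_\xi(Y,\gg)=0$, so $t\in\tg_\xi$ and we may take $X_t=t-Y$. For $t'\in\tg_\xi$ we have $\beta_\xi(\gg,t'-X_{t'})=0$ and $[t,t']=0$. Hence
$$\mu(t')=\beta_\xi(t-X_t,t'-X_{t'})=-\beta_\xi(t,X_{t'})=-\omega_\xi(t,t').$$
Comparing dimensions by Lemma~\ref{Dirac}(i), we obtain
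$$\LL_\xi=\{(t,\mu)\mid t\in\tg_\xi,\ \mu\vert_{\tg_\xi}=-\omega_\xi(t,\cdot)\}.$$
The pairing of $\widehat T$ with $\Lambda$ is perfect with values in $2\pi\ZZ$, so the second assertion follows. The last one holds because $p$ is invariant under the adjoint action of $G_T$.
\end{proof}

\subsection{The canonical partition}

For $\xi\in\gg^*$ we define subspaces $\qg_j=\qg_j(\xi)$ of $\gg$ recursively, starting from $\qg_0:=\cg$. Given $\qg_j$, let $F_j(\xi):=\xi+\qg_j^\perp\subseteq\gg^*$. Let $\Ab_j=\Ab_j(\xi)$ be the stabilizer of this affine subspace in $\Ab$, with Lie algebra $\ag_j$, and put
\begin{equation}\label{recursion}
\begin{aligned}
\ug_j&:=\{Y\in\gg\mid\ad Y\in{}^u\ag_j\},\\
\vg_j&:=\{Y\in\ug_j\mid[Y,\ug_j]\subseteq\qg_j\},\\
\qg_{j+1}&:=\{Y\in\vg_j\mid\xi([Y,\vg_j])=0\}.
\end{aligned}
\end{equation}
Note that $\ug_j$ is a nilpotent subalgebra containing $\zg$, and that $\qg_j(a\xi)=a\qg_j(\xi)$ for $a\in\Ab$.

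\begin{lemma}\label{partition}
The following assertions hold for all $j\ge0$.
\begin{enumerate}[{\rm(i)}]
\item $\qg_j$ is a subalgebra of ad-nilpotent elements with $\xi([\qg_j,\qg_j])=0$, and $F_j(\eta)=F_j(\xi)$ for all $\eta\in F_j(\xi)$.
\item $\ag_j=\{D\in\ag\mid\xi(D\qg_j)=0\}$.
\item $\qg_j+\zg\subseteq\qg_{j+1}$ and $[\qg_{j+1},\qg_{j+1}]\subseteq\qg_j\cap\Ker\xi$.
\item $\qg_{j+1}$ depends only on $F_j(\xi)$. It is invariant under $\Ab_j$, and $\Ab_{j+1}$ is the stabilizer of $\xi\vert_{\qg_{j+1}}$ in $\Ab_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertions (i) and (ii) are clear for $j=0$. Assume them for some $j$. The group $\Ab_j$ preserves $\qg_j$ and $\xi\vert_{\qg_j}$. So $\ad\qg_j$ is an ideal of $\ag_j$ consisting of nilpotent operators, and $\qg_j\subseteq\ug_j$. Since $\ad\ug_j\subseteq\ag_j$, we have $[\ug_j,\qg_j]\subseteq\qg_j\cap\Ker\xi$, and (iii) follows from \eqref{recursion}.

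As $[\vg_j,\vg_j]\subseteq\qg_j$, the space $\qg_{j+1}$ depends only on $F_j(\xi)$, hence is invariant under $\Ab_j$. If $a\in\Ab_{j+1}$, then $a\xi\in F_j(\xi)$, so $aF_j(\xi)=F_j(a\xi)=F_j(\xi)$ and $a\in\Ab_j$. This proves (iv). Now (i) and (ii) for $j+1$ follow from (ii)--(iv) for $j$.
\end{proof}

Once $\qg_{j+1}=\qg_j$, the sequence is constant. So it is constant for $j\ge n$, and we omit the index $n$, writing $\qg=\qg(\xi)$, $F(\xi)$, $\ug$, and $\vg$.

\begin{notation}\label{terminal}
For fixed $\xi$ let $H:=\alpha^{-1}(\Ab_n(\xi))$. By Lemma~\ref{partition}(ii), its Lie algebra is $\hg=\{Y\in\gg_T\mid\beta_\xi(Y,\qg)=0\}$. Both $\qg$ and $\ug$ are ideals of $\hg$. Let $\kg:=\{Y\in\hg\mid\beta_\xi(Y,\ug)=0\}$ be the stabilizer of $\xi\vert_\ug$ in $\hg$. We fix a Levi decomposition $\kg=\sg\dotplus\wg$, where $\wg$ is the radical.
\end{notation}

\begin{lemma}\label{structure}
The following assertions hold.
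\begin{enumerate}[{\rm(i)}]
\item $[\ug,\ug]\subseteq\qg$, and $\beta_\xi$ induces a nondegenerate form on $\ug/\qg$.
\item $\hg=\kg+\ug$, $[\kg,\wg]\subseteq\qg\subseteq\wg$, and $[\sg,\wg]+[\hg,\qg]\subseteq\qg\cap\Ker\xi$.
\item $\LL_\xi=\LL(\wg,\beta_\xi,p)$, where $\beta_\xi$ and $p$ are restricted to $\wg$.
\item $\LL_\eta=\LL_\xi$ for all $\eta\in F(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $\qg_{n+1}=\qg$, the form $\beta_\xi$ is nondegenerate on $\vg/\qg$. Hence $\mg:=\{Y\in\ug\mid\beta_\xi(Y,\vg)=0\}$ satisfies $\ug=\vg+\mg$ and $\vg\cap\mg=\qg$. Now $\mg$ is an ideal of $\ug$, being the centralizer of the ideal $\vg$ modulo $\qg\cap\Ker\xi$. The ideal $\mg/\qg$ of the nilpotent Lie algebra $\ug/\qg$ meets the center $\vg/\qg$ trivially. So $\mg=\qg$ and $\ug=\vg$.

(ii) By (i), $\hg=\kg+\ug$ and $\kg\cap\ug=\qg$. In particular $\qg\subseteq\wg$, and $\wg+\ug$ is a solvable ideal of $\hg$. As $\de\alpha(\hg)$ is an ideal of $\ag_n$, we have $\de\alpha(\wg)\subseteq{\rm rad}\,\ag_n$. Therefore $\ad[\kg,\wg]\subseteq{}^u\ag_n$, which gives $[\kg,\wg]\subseteq\ug\cap\kg=\qg$. The inclusion $[\hg,\qg]\subseteq\Ker\xi$ holds by the description of $\hg$. Then $[\sg,\wg]\subseteq\Ker\xi$ follows from $\sg=[\sg,\sg]$ and the Jacobi identity.

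(iii) Suppose $Y\in\gg_T$ and $\beta_\xi(Y,\cdot)=\mu\circ p$. Since $p(\ug)=0$, we have $Y\in\kg$. Since $p(\sg)=0$ and $\beta_\xi(\sg,\wg)=0$, the component $w\in\wg$ of $Y$ satisfies $p(w)=p(Y)$ and $\beta_\xi(w,\cdot)=\mu\circ p$ on $\wg$. So $\LL_\xi\subseteq\LL(\wg,\beta_\xi,p)$, and equality holds by Lemma~\ref{Dirac}(i).

(iv) For $Y\in\ug$, the element $\exp Y$ preserves $F(\xi)$ and maps $\xi\vert_\ug$ to $\xi\vert_\ug-\beta_\xi(Y,\cdot)$. By (i) and Lemma~\ref{rational}, we may therefore assume $\eta\vert_\ug=\xi\vert_\ug$. Then $\xi$ and $\eta$ give the same $\kg$ and $\wg$. They also give the same form on $\wg$, because $[\wg,\wg]\subseteq\qg$. Now use (iii).
\end{proof}

\subsection{Lifting polynomials to the enveloping algebra}

Let $\Uc$ be the enveloping algebra of $\gg_\CC$. For $\xi\in\gg^*$ let $\Ic(\xi)$ be the right ideal of $\Uc$ generated by the elements $Y-\ie\xi(Y)$ with $Y\in\qg(\xi)$. It depends only on $F(\xi)$, and it is proper by the Poincar\'e--Birkhoff--Witt theorem.

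\begin{proposition}\label{lift}
For each $\zeta\in\widehat C$ there exist a nonzero real polynomial $P$ on $\Xi_\zeta$ and an element $u\in\Uc$ with
\begin{equation}\label{represents}
u-P(\xi)\in\Ic(\xi)\quad\text{for all }\xi\in\Xi_\zeta,
\end{equation}
such that one of the following holds.
\begin{enumerate}[{\rm(a)}]
\item Every $\xi\in\Xi_\zeta$ with $P(\xi)\ne0$ is tame.
\item The tame points of $\Xi_\zeta$ lie in a countable union of proper algebraic subsets.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Rc$ be the set of real polynomials $P$ on $\Xi_\zeta$ for which some $u$ satisfies \eqref{represents}.

Step 1. The set $\Rc$ is a unital algebra, since $uu'-PP'=(u-P)u'+P(u'-P')$. It also has the following property.
\begin{itemize}
\item[$(*)$] If $Y\colon\Xi_\zeta\to\gg$ has its coordinates in $\Rc$ and $Y(\xi)\in\qg(\xi)$ for all $\xi$, then the polynomial $\xi\mapsto\xi(Y(\xi))$ belongs to $\Rc$.
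\end{itemize}
Indeed, write $Y(\xi)=\sum_kP_k(\xi)X_k$ with $X_k\in\gg$, and let $u_k$ correspond to $P_k$. Modulo the right ideal $\Ic(\xi)$ we have $\sum_ku_kX_k\equiv Y(\xi)\equiv\ie\xi(Y(\xi))$.

Step 2. Call a family of subspaces $W(\xi)$ of a fixed vector space \emph{admissible} if there are $0\ne P\in\Rc$ and maps $w_1,\dots,w_r$ with coordinates in $\Rc$ that form a basis of $W(\xi)$ whenever $P(\xi)\neq0$. Cramer's rule, applied to a nonzero minor of maximal order, shows that the kernels and the ranges of a matrix over $\Rc$ form admissible families. We claim that $\qg_j(\xi)$ is admissible for every $j$. This is clear for $j=0$.

Suppose that $\qg_j(\xi)$ has the basis $Y_1(\xi),\dots,Y_r(\xi)$ where $P(\xi)\ne0$, as in the definition. After multiplying each $Y_k$ by $P$, we have $Y_k(\xi)\in\qg(\xi)$ for all $\xi$. By $(*)$, the linear system
$$\eta(Y_k(\xi))=\xi(Y_k(\xi)),\qquad k=1,\dots,r,$$
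for the unknown $\eta\in\gg^*$ has its coefficients and right-hand sides in $\Rc$. So, off the zero set of some $0\neq P'\in\Rc$, it has a solution $\eta_j(\xi)\in F_j(\xi)$ with coordinates in $\Rc[1/P']$. By Lemma~\ref{partition}, $\xi$ may be replaced by $\eta_j(\xi)$ in Lemma~\ref{partition}(ii) and in \eqref{recursion}. Recall also that ${}^u\ag_j$ is the kernel of the trace form. Thus $\ag_j$, ${}^u\ag_j$, $\ug_j$, $\vg_j$, and $\qg_{j+1}$ are successively obtained by solving linear systems over $\Rc$, off the zero set of a nonzero element of $\Rc$. This proves the claim.

Step 3. By Lemma~\ref{structure}(iv), $\LL_\xi=\LL_{\eta_n(\xi)}$, so the family $\LL_\xi$ is admissible. Choose $P\in\Rc$ and $w_1,\dots,w_r$ for it. If $\LL_\xi$ is one and the same rational subspace whenever $P(\xi)\ne0$, then (a) holds by Lemma~\ref{rational}. Otherwise, for each of the countably many rational subspaces $\LL$ of dimension $\dim\tg$, the conditions $w_1(\xi),\dots,w_r(\xi)\in\LL$ define a proper algebraic subset. These subsets and the zero set of $P$ contain all tame points, so (b) holds.
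\end{proof}

\section{Main results on the type I property}\label{S4}

We keep Setting~\ref{sett}. For $\zeta\in\widehat C$ put $\lambda_\zeta:=\Ind_C^G\zeta$ and $\Ac_\zeta:=\lambda_\zeta(C^*(G))$. Then $\lambda_G=\bigoplus_\zeta\lambda_\zeta$ and $C^*_r(G)=\bigoplus_\zeta\Ac_\zeta$.

\begin{theorem}\label{typeI}
For every connected Lie group $G$ the following assertions are equivalent.
\begin{enumerate}[{\rm(i)}]
\item The group $G$ is type~I.
\item The $C^*$-algebra $C^*_r(G)$ is type~I.
\item Every point of $\Xi$ is tame.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{dichotomy}
For every connected Lie group $G$ and every $\zeta\in\widehat C$, exactly one of the following cases occurs.
\begin{enumerate}[{\rm(I)}]
\item The tame points contain a nonempty Zariski open subset of $\Xi_\zeta$, the representation $\lambda_\zeta$ is type~I, and $\Ac_\zeta$ has an essential ideal of type~I.
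\item The tame points of $\Xi_\zeta$ lie in a countable union of proper algebraic subsets, the representation $\lambda_\zeta$ is type~II, and $\Ac_\zeta$ is antiliminary.
\end{enumerate}
\end{theorem}

The orbits of $G$ that arise in Mackey's theory need not be locally closed. We therefore begin by replacing $G$ with a larger group that has an equivalent representation theory.

\begin{notation}\label{E}
Let $E:=(\widehat T\times\TT)\rtimes G_T$, where $g\in G_T$ acts by $(\mu,z)\mapsto(\mu,p(g)^\mu z)$. The subgroup $G$ is normal in $E$ and commutes with $\widehat T\times\TT$. We extend $\alpha$ to $E$, trivially on $\widehat T\times\TT$, so that $E$ acts on $\gg$ and $\gg^*$. A representation of a subgroup of $E$ containing $\TT$ is \emph{genuine} if each $z\in\TT$ acts as the scalar $z$. For a representation $\pi$ of $G$ we put
$$\pi^\sharp:=\Ind_{G\times\widehat T\times\TT}^E(\pi\otimes1\otimes\id).$$
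\end{notation}

The genuine characters of $\widehat T\times\TT$ form a single $E$-orbit, with stabilizer $G\times\widehat T\times\TT$. By Lemma~\ref{Mackey}(i), every genuine representation of $E$ has the form $\pi^\sharp$, and $\pi$ and $\pi^\sharp$ have isomorphic commutants. Moreover
\begin{equation}\label{restriction}
\pi^\sharp\vert_G\simeq\int_T^\oplus\pi\circ s\ \de s.
\end{equation}
The map $s\mapsto(\pi\circ s)(f)$ is norm continuous for $f\in C^*(G)$. Hence $\pi$ is weakly contained in $\pi^\sharp\vert_G$.

Now let $\xi\in\Xi$, and let $Q_j=Q_j(\xi)$ be the analytic subgroup of $G$ with Lie algebra $\qg_j(\xi)$. Thus $Q_0=C$. For $j\ge1$, the group $\Ad(Q_j)$ is unipotent, hence closed and simply connected, and $\zg\subseteq\qg_j$. So $Q_j$ is closed, $Q_j/Z^\circ\simeq\Ad(Q_j)$, and $Q_j/C$ is simply connected. It follows that $\ie\xi$ integrates to a character $\chi_\xi$ of $Q_j$, and that $Q_{j+1}/Q_j$ is a vector group.

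Let $E_j(\xi)$ be the preimage of $\Ab_j(\xi)$ in $E$. It normalizes $Q_j$ and fixes $\chi_\xi\vert_{Q_j}$. A representation of $E_j(\xi)$ is called \emph{$\xi$-isotypic} if it is genuine and restricts to a multiple of $\chi_\xi$ on $Q_j$. Finally, let
$$\rho_j(\xi):=\Ind_{Q_j\times\TT}^E(\chi_\xi\otimes\id).$$
This representation depends only on $F_j(\xi)$. As before, we omit the index $j=n$.

\begin{lemma}\label{reduction}
Let $\zeta\in\widehat C$.
\begin{enumerate}[{\rm(i)}]
\item For $\xi\in\Xi_\zeta$, the representation $\rho_j(\xi)$ is the direct integral of the $\rho_{j+1}(\eta)$ with respect to Lebesgue measure on the affine space $F_j(\xi)/\qg_{j+1}(\xi)^\perp$.
\item If $\xi\in\Xi_\zeta$ and $\sigma$ is a $\xi$-isotypic representation of $E(\xi)$, then $\sigma$ and $\Ind_{E(\xi)}^E\sigma$ have isomorphic commutants.
\item Every genuine factor representation of $E$ in which $C$ acts by $\zeta$ is induced as in {\rm(ii)}, for some $\xi\in\Xi_\zeta$.
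\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_j:=\Ker(\chi_\xi\vert_{Q_j})$. By Lemma~\ref{partition}, $Q_{j+1}/N_j$ is a closed abelian normal subgroup of $E_j(\xi)/N_j$. Its characters extending $\chi_\xi\vert_{Q_j}$ are the $\chi_\eta$ with $\eta\in F_j(\xi)$, and they form the affine space in (i). The Fourier transform on $Q_{j+1}/Q_j$ and induction in stages give (i).

The stabilizer of $\chi_\eta\vert_{Q_{j+1}}$ in $E_j(\xi)=E_j(\eta)$ is $E_{j+1}(\eta)$, by Lemma~\ref{partition}(iv). The orbits of $E_j(\xi)$ in $\qg_{j+1}^*$ are locally closed, by Lemma~\ref{hull}. Since $E_0(\xi)=E$, we obtain (ii) and (iii) by applying Lemma~\ref{Mackey} for $j=0,\dots,n-1$.
\end{proof}

\begin{proposition}\label{types}
Let $\xi\in\Xi$.
\begin{enumerate}[{\rm(i)}]
\item If $\xi$ is tame, then every $\xi$-isotypic representation of $E(\xi)$ is type~I.
\item If $\xi$ is not tame, then $\rho(\xi)$ is purely non-type~I.
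\end{enumerate}
\end{proposition}

\begin{proof}
We use Notation~\ref{terminal}. The group $E':=(\widehat T\times\TT)\rtimes H^\circ Z$ is open and normal in $E(\xi)=(\widehat T\times\TT)\rtimes H$, and has finite index by Lemma~\ref{hull}. Let $\sigma$ be a genuine representation of $E'$ that restricts to a multiple of $\chi_\xi$ on $Q$, and put $\Mc:=\sigma(E')''$. By Lemmas \ref{vN}(iv) and \ref{reduction}(ii), it suffices to prove two statements. If $\xi$ is tame, then $\Mc$ is type~I. If $\xi$ is not tame and $\sigma=\Ind_{Q\times\TT}^{E'}(\chi_\xi\otimes\id)$, then $\Mc$ is purely non-type~I.

Step 1. We decompose $\Mc$. Let $U$ be the analytic subgroup with Lie algebra $\ug$. By Lemma~\ref{structure}(i), the operators $W(Y):=\ee^{-\ie\xi(Y)}\sigma(\exp Y)$, for $Y\in\ug$, depend only on $Y+\qg$ and satisfy the Weyl relations of the symplectic space $\ug/\qg$. So $\Mc_U:=\sigma(U)''$ is a type~I factor, by the Stone--von Neumann theorem.

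Let $K$ be the simply connected Lie group with Lie algebra $\kg$, with its canonical morphism $\iota\colon K\to H^\circ$. It fixes $\xi\vert_\ug$ and acts symplectically on $\ug/\qg$, and this action lifts to the metaplectic group. The metaplectic representation \cite[Ch.~4]{Fo89} therefore gives a unitary representation $\nu\colon K\to\Mc_U$, trivial on $\exp\qg$, with
$$\nu(k)W(Y)\nu(k)^*=W(\Ad(\iota(k))Y)=\sigma(\iota(k))W(Y)\sigma(\iota(k))^*.$$
Hence $\tau(k):=\nu(k)^*\sigma(\iota(k))$ is a representation of $K$ that commutes with $\Mc_U$, and $\tau(\exp Y)=\ee^{\ie\xi(Y)}$ for $Y\in\qg$.

Let $S\subseteq K$ be the analytic subgroup with Lie algebra $\sg$. By Lemma~\ref{structure}(ii), modulo the ideal $\qg\cap\Ker\xi$ the algebra $\wg$ commutes with $\sg$ and is at most two-step nilpotent. Thus $\tau(S)$ commutes with $\tau(\exp\wg)$, and
$$\tau(\exp w)\tau(\exp w')=\ee^{\ie\beta_\xi(w,w')/2}\tau(\exp(w+w'))\quad\text{for }w,w'\in\wg.$$
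For $\mu\in\widehat T$, the operator $\sigma(\mu)$ commutes with $\Mc_U$ and $\tau(S)$, and satisfies $\tau(\exp w)\sigma(\mu)=\ee^{\ie\mu(p(w))}\sigma(\mu)\tau(\exp w)$. Consequently
$$V(w,\mu):=\tau(\exp w)\sigma(\mu)$$
is an $m$-representation of $\Delta=\wg\times\widehat T$, for the multiplier \eqref{mult} associated with $(\wg,\beta_\xi,p)$. The group $E'$ is generated by
\begin{equation}\label{generators}
U,\quad\iota(S),\quad Z,\quad\TT,\quad\iota(\exp\wg),\quad\widehat T.
\end{equation}
So $\Mc$ is generated by the four mutually commuting algebras $\Mc_U$, $\tau(S)''$, $\sigma(Z)''$, and $V(\Delta)''$.

The first three are type~I; for $\tau(S)''$ this is Harish-Chandra's theorem that connected semisimple Lie groups are type~I \cite{HC53}. If $\xi$ is tame, the fourth is type~I by Lemmas \ref{rational}, \ref{structure}(iii), and \ref{Dirac}(ii). Then $\Mc$ is type~I by Lemma~\ref{vN}(i).

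Step 2. Now let $\xi$ be non-tame and $\sigma=\Ind_{Q\times\TT}^{E'}(\chi_\xi\otimes\id)$. If $\psi$ is a continuous character of $E'$ that is trivial on $Q\times\TT$, then the operator $M_\psi$ of multiplication by $\psi$ satisfies $M_\psi\sigma(x)M_\psi^*=\psi(x)\sigma(x)$. It thus implements an automorphism of $\Mc$. We use two families of such characters.

For $s\in T$, let $\psi_s$ be trivial on $\TT\times H^\circ Z$, with $\psi_s(\mu)=s^\mu$. This gives an action $\gamma$ of $T$ on $\Mc$, implemented by a strongly continuous unitary group. Averaging over $T$ shows that its fixed-point algebra is $\sigma(H^\circ Z)''$. Also $\gamma_s(V(w,\mu))=s^\mu V(w,\mu)$.

For $b\in\Delta$, Step~1 shows that $V(b)\sigma(x)V(b)^*=\psi_b(x)\sigma(x)$ for a continuous character $\psi_b$ of $E'$. This character is trivial on the first four sets in \eqref{generators}, and on the last two it is given by
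$$\psi_b(\iota(\exp w))=\kappa(b,(w,0)),\qquad\psi_b(\mu)=\kappa(b,(0,\mu)).$$
Choose $b_k=(w_k,\mu_k)$ as in Lemma~\ref{Dirac}(iii), and put $v_k:=V(b_k)$. Then $\psi_{b_k}\to1$ pointwise, so $M_{\psi_{b_k}}\to1$ strongly by dominated convergence. Hence $v_k^*yv_k\to y$ strongly for every $y\in\Mc$, and therefore
\begin{equation}\label{central}
v_ky-yv_k\to0\quad\text{strongly, for every }y\in\Mc.
\end{equation}

Step 3. Suppose that the largest central projection $z$ with $z\Mc$ of type~I is nonzero. It is fixed by $\gamma$. Let $e$ be an abelian projection with central support $z$, and write $ev_ke=c_ke$ with $c_k$ central in $z\Mc$ and $\Vert c_k\Vert\le1$. If $y\in\Mc$ and $f$ is a vector with $ef=f$, then
$$(v_k-c_k)yf=(v_ky-yv_k)f+y(v_ke-ev_k)f\to0$$
by \eqref{central}. Such vectors $yf$ span a dense subspace of the range of $z$, so $v_kz-c_k\to0$ strongly. Define the central elements
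$$c_k':=\int_T\overline{s^{\mu_k}}\,\gamma_s(c_k)\,\de s.$$
For every vector $f$ we have
$$\Vert(v_kz-c_k')f\Vert\le\int_T\Vert(v_kz-c_k)M_{\psi_s}^*f\Vert\,\de s\to0.$$
So we can fix $k$ with $c'_k\ne0$. The operator $d:=(c_k')^*v_k$ is nonzero and fixed by $\gamma$, hence $d\in\sigma(H^\circ Z)''$.

Let $b\in\Delta$ annihilate the subgroup $\Theta(\wg)$ of $\widehat\Delta$. Then $\psi_b$ is trivial on $H^\circ Z$, so $V(b)$ commutes with $d$. But $c_k'$ is central, so $V(b)dV(b)^*=\kappa(b,b_k)d$. Thus $\Theta(b_k)$ is trivial on the annihilator of $\Theta(\wg)$. By Pontryagin duality $\Theta(b_k)\in\overline{\Theta(\wg)}$, contrary to the choice of $b_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{typeI}]
It is clear that (i) implies (ii).

(ii)$\Rightarrow$(iii) Suppose that $\xi\in\Xi$ is not tame, and write $\rho(\xi)=\pi^\sharp$. By Proposition~\ref{types}(ii), $\pi$ is not type~I. Since $\rho(\xi)$ is induced from an amenable subgroup, it is weakly contained in $\lambda_E$. Hence $\pi^\sharp\vert_G$, and with it $\pi$, is weakly contained in $\lambda_G$. So $C^*_r(G)$ is not type~I.

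(iii)$\Rightarrow$(i) If $\pi$ is a factor representation of $G$, then $\pi^\sharp$ is a genuine factor representation of $E$, in which the central subgroup $C$ acts by a character. By Lemma~\ref{reduction} and Proposition~\ref{types}(i), $\pi^\sharp$ is type~I, hence so is $\pi$.
\end{proof}

For the second theorem we fix $\zeta$, and take $P$ and $u$ from Proposition~\ref{lift}. We regard $u$ as a distribution on $G$ supported at the identity. Let $\Jc$ be the smallest $T$-invariant closed two-sided ideal of $C^*(G)$ that contains $u*\varphi$ for all $\varphi\in C_c^\infty(G)$.

\begin{lemma}\label{ideal}
Let $\xi\in\Xi_\zeta$, let $\sigma$ be a $\xi$-isotypic representation of $E(\xi)$, and let $\Pi$ be the restriction to $G$ of $\Ind_{E(\xi)}^E\sigma$.
\begin{enumerate}[{\rm(i)}]
\item If $P$ vanishes on $G_T\xi$, then $\Pi(\Jc)=0$.
\item If $P(\xi)\neq0$, then $\Pi$ is nondegenerate on $\Jc$.
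\end{enumerate}
\end{lemma}

\begin{proof}
Realize the induced representation by left translations on equivariant vector-valued functions on $E$. Let $\Dc$ be the dense subspace of smooth functions with compact support modulo $E(\xi)$. It is invariant under $\de\Pi(\Uc)$ and $\Pi(C_c^\infty(G))$. The modular functions of $E$ and $E(\xi)$ are trivial on $Q$, because $Q$ acts unipotently on their Lie algebras. So for $f\in\Dc$, $x\in E$, and $Y\in\qg(x\xi)=\Ad(x)\qg(\xi)$ we have
$$(\de\Pi(Y)f)(x)=\frac{\de}{\de r}\Big\vert_{r=0}f\bigl(x\exp(-r\Ad(x)^{-1}Y)\bigr)=\ie(x\xi)(Y)f(x).$$
Thus $(\de\Pi(u')f)(x)=0$ for every $u'\in\Ic(x\xi)$. By \eqref{represents}, $\de\Pi(u)$ acts on $\Dc$ as multiplication by $\widetilde P(x):=P(x\xi)$. This is a function on $E/E(\xi)$, since \eqref{represents} forces $P$ to be constant on $F(\xi)$. Therefore
$$\Pi(u*\varphi)f=\widetilde P\cdot\Pi(\varphi)f\quad\text{for }f\in\Dc,\ \varphi\in C_c^\infty(G).$$

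The kernel of $\Pi$ is $T$-invariant, because $\Pi$ extends to $E$. So (i) follows. In (ii), let $\varphi$ run through an approximate identity with shrinking supports. We find that $\widetilde P\Dc$ lies in the essential subspace of $\Pi(\Jc)$. The function $\widetilde P$ comes from a nonzero analytic function on the connected group $G_T$, so it is nonzero almost everywhere. Hence $\widetilde P\Dc$ is dense.
\end{proof}

\begin{lemma}\label{Fubini}
Consider a property of representations of $E$ that holds for a direct integral whenever it holds for almost all fibers. If $\rho(\xi)$ has this property for Lebesgue-almost all $\xi\in\Xi_\zeta$, then some multiple of $\lambda_\zeta^\sharp$ has it.
\end{lemma}

\begin{proof}
Let $N\subseteq\Xi_\zeta$ be a Borel null set outside which $\rho(\xi)$ has the property. We show by descending induction on $j$ that $\rho_j(\xi)$ has the property whenever $N\cap F_j(\xi)$ is null in $F_j(\xi)$. For $j=n$, there is $\eta\in F(\xi)\setminus N$, and $\rho(\xi)=\rho(\eta)$. For $j<n$, the sets $F_{j+1}(\eta)$ with $\eta\in F_j(\xi)$ are the cosets of the fixed subspace $\qg_{j+1}(\xi)^\perp$. By Fubini's theorem, $N$ is null in almost all of them, and we conclude by Lemma~\ref{reduction}(i).

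For $j=0$ we have $F_0(\xi)=\Xi_\zeta$, so $\Ind_{C\times\TT}^E(\zeta\otimes\id)$ has the property. Induce first to $C\times\widehat T\times\TT$ and decompose into characters. All these characters are conjugate under $T$, so we obtain a multiple of $\lambda_\zeta^\sharp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}]
The two cases exclude each other. We show that the alternatives (a) and (b) of Proposition~\ref{lift} lead to (I) and (II), respectively.

Assume (a). Let $\pi$ be a factor representation of $G$ in which $C$ acts by $\zeta$, with $\pi(\Jc)\ne0$. Then $\pi^\sharp\vert_G$ does not vanish on $\Jc$. Write $\pi^\sharp=\Ind_{E(\xi)}^E\sigma$ by Lemma~\ref{reduction}(iii). By Lemma~\ref{ideal}(i), $P(g\xi)\ne0$ for some $g\in G_T$. So $g\xi$ is tame, and $\xi$ is tame by Lemma~\ref{rational}. Hence $\pi$ is type~I by Proposition~\ref{types}(i). Every factor representation of the ideal $\Jc_\zeta:=\lambda_\zeta(\Jc)$ of $\Ac_\zeta$ extends to such a $\pi$, so $\Jc_\zeta$ is type~I.

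By Lemma~\ref{ideal}(ii), $\rho(\xi)\vert_G$ is nondegenerate on $\Jc$ for almost all $\xi\in\Xi_\zeta$. By Lemma~\ref{Fubini}, so is $\lambda^\sharp_\zeta\vert_G$. Since $\Jc$ is $T$-invariant, \eqref{restriction} shows that $\lambda_\zeta$ is nondegenerate on $\Jc$. Therefore $\Jc_\zeta$ is essential in $\Ac_\zeta$, and $\lambda_\zeta(G)''=\Jc_\zeta''$ is type~I.

Assume (b). By Proposition~\ref{types}(ii), $\rho(\xi)$ is purely non-type~I for almost all $\xi\in\Xi_\zeta$. By Lemmas \ref{vN}(iii) and \ref{Fubini}, so are $\lambda_\zeta^\sharp$ and $\lambda_\zeta$. The regular representation of a connected group is semifinite \cite{Di69b}, \cite{Pu72}, so $\lambda_\zeta$ is type~II. A nonzero type~I ideal of $\Ac_\zeta$ would give a nonzero type~I subrepresentation of $\lambda_\zeta$. Hence $\Ac_\zeta$ is antiliminary.
\end{proof}

\begin{corollary}\label{AK}
Assume that $C$ is trivial, as is the case when $G$ is simply connected.
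\begin{enumerate}[{\rm(i)}]
\item $G$ is type~I if and only if, for every $\xi\in\gg^*$, the orbit $G\xi$ is locally closed and $\omega_\xi=0$.
\item Either $\lambda_G$ is type~I and $C^*_r(G)$ has an essential type~I ideal, or $\lambda_G$ is type~II and $C^*_r(G)$ is antiliminary.
\end{enumerate}
\end{corollary}

\begin{proof}
Here $\Xi=\gg^*$, so (ii) is Theorem~\ref{dichotomy}. For $r\neq0$ we have $\tg_{r\xi}=\tg_\xi$ and $\omega_{r\xi}=r\omega_\xi$. So all the points $r\xi$ are tame if and only if $\tg_\xi$ is rational and $\omega_\xi=0$. Now apply Theorem~\ref{typeI}.
\end{proof}

\begin{remark}
Auslander and Kostant require that each orbit be locally closed with exact symplectic form. Exactness makes the areas of all 2-tori vanish. Their conditions are therefore sufficient for every connected Lie group, although they are not necessary, as ${\rm SU}(2)$ shows.
\end{remark}

\begin{corollary}
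Let $L$ be a locally compact group with $L/L^\circ$ compact. The following assertions are equivalent.
\begin{enumerate}[{\rm(i)}]
\item $L$ is type~I.
\item $C^*_r(L)$ is type~I.
\item For every compact normal subgroup $N$ such that $L/N$ is a Lie group, the group $(L/N)^\circ$ satisfies condition {\rm(iii)} of Theorem~\ref{typeI}.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (i) implies (ii). The algebra $C^*_r((L/N)^\circ)$ embeds in the direct summand $C^*_r(L/N)$ of $C^*_r(L)$, and subalgebras of type~I $C^*$-algebras are type~I. So (ii) implies (iii) by Theorem~\ref{typeI}. Every factor representation of $L$ factors through some $L/N$ as in (iii), by \cite{Li72}, and $L/N$ has finitely many components. Thus (iii) implies (i), by Theorem~\ref{typeI} and Lemma~\ref{vN}(iv).
\end{proof}

\section{Application to linear dynamical systems}\label{S5}

The next result extends the dichotomy of \cite[Cor.~4.13]{BB21} from abelian to arbitrary simply connected Lie groups.

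\begin{corollary}
Let a simply connected Lie group $H$ act linearly on a finite-dimensional real vector space $\Vc$. Then the reduced crossed product $\mathcal C_0(\Vc)\rtimes_rH$ either has an essential type~I ideal or is antiliminary. The first case occurs if and only if almost every point of the dual of the Lie algebra of $\Vc^*\rtimes H$ is tame.
\end{corollary}

\begin{proof}
The crossed product is the reduced $C^*$-algebra of the simply connected group $\Vc^*\rtimes H$, so Theorem~\ref{dichotomy} applies with $C$ trivial.
\end{proof}

\begin{remark}
By \cite[Th.~2.1]{ArBa86}, a $C^*$-algebra is antiliminary if and only if its type~III factorial states are weak$^*$ dense among all its factorial states; compare \cite[Rem.~5.6]{BB21}. Corollary~\ref{AK} thus settles the size of the type~III part of $C^*_r(G)$ for every simply connected $G$. If $\lambda_G$ is type~II, the type~III factorial states are dense. If $\lambda_G$ is type~I, the kernels of the type~III factor representations lie in a closed nowhere dense subset of the primitive ideal space.
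\end{remark}

\begin{example}
Let $N$ be a simply connected nilpotent Lie group with a morphism to the diagonal torus $\TT^k$ that has dense range and differential $\phi\colon\nn\to\RR^k$. For $G=\CC^k\rtimes N$ we may take $T=\TT^k$, with $\Lambda=(2\pi\ZZ)^k$. Let $\xi=(v,\eta)\in(\CC^k)^*\times\nn^*$, where $v$ is nonzero on each coordinate line.

An element $Y=w+X+t$ of $\gg_T=\CC^k\dotplus\nn\dotplus\tg$ satisfies $\beta_\xi(Y,\gg)=0$ if and only if $t=-\phi(X)$ and $\eta([X,X'])=v(\phi(X')w)$ for all $X'\in\nn$. As $w$ varies, $t'\mapsto v(t'w)$ runs through $\tg^*$. Hence
$$\tg_\xi=\{\phi(X)\mid\eta([X,\Ker\phi])=0\},\qquad\omega_\xi(\phi(X),\phi(X'))=-\eta([X,X']),$$
where in the second formula $X$ and $X'$ are as in the first. Let $k=2$, let $N$ be the Heisenberg group with $[X_1,X_2]=X_3$, and let $\theta$ be irrational.

(a) Take $\phi(X_1)=(1,\theta)$ and $\phi(X_2)=0$. Then $\tg_\xi=0$ if $\eta(X_3)\ne0$, and $\tg_\xi=\RR(1,\theta)$ otherwise. So $G$ is not type~I, but $C^*(G)$ has an essential type~I ideal. This happens although almost no $N$-orbit in $\CC^2$ is locally closed; compare \cite[Prop.~4.14]{BB21}.

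(b) Take $\phi(X_1)=(1,0)$ and $\phi(X_2)=(0,1)$, so that $G$ is the group of \cite{Di61}. Then $\tg_\xi=\tg$, and the two standard generators of $\Lambda$ sweep out a torus of area $-4\pi^2\eta(X_3)$. So $C^*(G)$ is antiliminary. The points $\xi$ for which $v$ vanishes on a coordinate line are tame, since they are fixed by a coordinate circle of $T$.

For $c>0$, the quotient $G_c:=G/\exp(c\ZZ X_3)$ has a one-dimensional central torus, and the components of $\Xi$ are given by $\eta(X_3)=2\pi l/c$ with $l\in\ZZ$. Thus $G_c$ is type~I if and only if $c\in\pi^2\QQ$. For the other values of $c$, case (I) of Theorem~\ref{dichotomy} occurs for $l=0$ and case (II) for all $l\ne0$. So Corollary~\ref{AK}(ii) can fail when $C$ is nontrivial.
\end{example}

\begin{example}
Let $\Vc=M_3(\CC)\oplus M_3(\CC)$ and $G=\Vc\rtimes({\rm SL}(3,\CC)\times\RR)$, where
$$(g,r)(x_1,x_2)=(\ee^{\ie r}gx_1,\ee^{\ie\theta r}gx_2)$$
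with $\theta$ irrational. This group is simply connected, and $T=\TT^2$ acts by scalars on the two summands. Suppose that $\xi\vert_\Vc$ is given by a pair of invertible matrices. Their determinants are invariant under $N:=\Vc\rtimes{\rm SL}(3,\CC)$, which shows that $\tg_\xi=\RR(1,\theta)$. So $\lambda_G$ is type~II and $C^*_r(G)$ is antiliminary.

On the other hand, $N$ has Kazhdan's property (T) \cite[Ch.~1]{BHV08}. Hence $C^*(G/N)\simeq\mathcal C_0(\RR)$ is a direct summand of $C^*(G)$, and $C^*(G)$ is not antiliminary. So in Corollary~\ref{AK}(ii) the reduced $C^*$-algebra cannot be replaced by the full one.
\end{example}

\begin{thebibliography}{AuKo71}

\bibitem[ArBa86]{ArBa86}
{\sc R.J.~Archbold, C.J.K.~Batty}, On factorial states of operator algebras. III. {\it J. Operator Theory} {\bf 15} (1986), 53--81.

\bibitem[ACO16]{ACO16}
{\sc D.~Arnal, B.~Currey, V.~Oussa}, Characterization of regularity for a connected Abelian action. {\it Monatsh. Math.} {\bf 180} (2016), 1--37.

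\bibitem[AuKo71]{AuKo71}
{\sc L.~Auslander, B.~Kostant}, Polarization and unitary representations of solvable Lie groups. {\it Invent. Math.} {\bf 14} (1971), 255--354.

\bibitem[BK73]{BK73}
{\sc L.~Baggett, A.~Kleppner}, Multiplier representations of abelian groups. {\it J. Funct. Anal.} {\bf 14} (1973), 299--324.

\bibitem[BHV08]{BHV08}
{\sc B.~Bekka, P.~de la Harpe, A.~Valette}, {\it Kazhdan's property (T)}. Cambridge University Press, 2008.

\bibitem[BB21]{BB21}
{\sc I.~Belti\c t\u a, D.~Belti\c t\u a}, Linear dynamical systems of nilpotent Lie groups. arXiv:1910.08738.

\bibitem[Bo74]{Bo74}
{\sc N.~Bourbaki}, {\it Topologie g\'en\'erale}. Chap. 5 \`a 10. Hermann, Paris, 1974.

\bibitem[Co90]{Co90}
{\sc T.J.~Courant}, Dirac manifolds. {\it Trans. Amer. Math. Soc.} {\bf 319} (1990), 631--661.

\bibitem[Di57]{Di57}
{\sc J.~Dixmier}, Sur les repr\'esentations unitaires des groupes de Lie alg\'ebriques. {\it Ann. Inst. Fourier} {\bf 7} (1957), 315--328.

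\bibitem[Di61]{Di61}
{\sc J.~Dixmier}, Sur le rev\^etement universel d'un groupe de Lie de type I. {\it C. R. Acad. Sci. Paris} {\bf 252} (1961), 2805--2806.

\bibitem[Di69a]{Di69a}
{\sc J.~Dixmier}, {\it Les $C^*$-alg\`ebres et leurs repr\'esentations}. Deuxi\`eme \'edition. Gauthier-Villars, Paris, 1969.

\bibitem[Di69b]{Di69b}
{\sc J.~Dixmier}, Sur la repr\'esentation r\'eguli\`ere d'un groupe localement compact connexe. {\it Ann. Sci. \'Ecole Norm. Sup. (4)} {\bf 2} (1969), 423--436.

\bibitem[Du82]{Du82}
{\sc M.~Duflo}, Th\'eorie de Mackey pour les groupes de Lie alg\'ebriques. {\it Acta Math.} {\bf 149} (1982), 153--213.

\bibitem[Fo89]{Fo89}
{\sc G.B.~Folland}, {\it Harmonic analysis in phase space}. Princeton University Press, 1989.

\bibitem[Fo16]{Fo16}
{\sc G.B.~Folland}, {\it A course in abstract harmonic analysis}. Second edition. CRC Press, 2016.

\bibitem[Gl61]{Gl61}
{\sc J.~Glimm}, Locally compact transformation groups. {\it Trans. Amer. Math. Soc.} {\bf 101} (1961), 124--138.

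\bibitem[Go78]{Go78}
{\sc M.~Goto}, On a class of type I solvable Lie groups I. {\it J. Math. Soc. Japan} {\bf 30} (1978), no.~4.

\bibitem[HC53]{HC53}
{\sc Harish-Chandra}, Representations of a semisimple Lie group on a Banach space. I. {\it Trans. Amer. Math. Soc.} {\bf 75} (1953), 185--243.

\bibitem[Li72]{Li72}
{\sc R.L.~Lipsman}, Representation theory of almost connected groups. {\it Pacific J. Math.} {\bf 42} (1972), 453--467.

\bibitem[Li82]{Li82}
{\sc R.L.~Lipsman}, Type I criteria and the Plancherel formula for Lie groups with co-compact radical. {\it Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} {\bf 9} (1982), 263--285.

\bibitem[Ma58]{Ma58}
{\sc G.W.~Mackey}, Unitary representations of group extensions. I. {\it Acta Math.} {\bf 99} (1958), 265--311.

\bibitem[OV90]{OV90}
{\sc A.L.~Onishchik, \`E.B.~Vinberg}, {\it Lie groups and algebraic groups}. Springer, Berlin, 1990.

\bibitem[Po83]{Po83}
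{\sc D.~Poguntke}, Simple quotients of group $C^*$-algebras for two step nilpotent groups and connected Lie groups. {\it Ann. Sci. \'Ecole Norm. Sup. (4)} {\bf 16} (1983), 151--172.

\bibitem[Pu71]{Pu71}
{\sc L.~Puk\'anszky}, Unitary representations of solvable Lie groups. {\it Ann. Sci. \'Ecole Norm. Sup. (4)} {\bf 4} (1971), 457--608.

\bibitem[Pu72]{Pu72}
{\sc L.~Puk\'anszky}, Action of algebraic groups of automorphisms on the dual of a class of type I groups. {\it Ann. Sci. \'Ecole Norm. Sup. (4)} {\bf 5} (1972), 379--395.

\bibitem[Pu78]{Pu78}
{\sc L.~Puk\'anszky}, Unitary representations of Lie groups with cocompact radical and applications. {\it Trans. Amer. Math. Soc.} {\bf 236} (1978), 1--49.

\bibitem[TW04]{TW04}
{\sc X.~Tang, A.~Weinstein}, Quantization and Morita equivalence for constant Dirac structures on tori. arXiv:math/0305413.

\bibitem[To59]{To59}
{\sc J.~Tomiyama}, On the projection of norm one in $W^*$-algebras. III. {\it T\^ohoku Math. J. (2)} {\bf 11} (1959), 125--129.

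\end{thebibliography}
\end{document}
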